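\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\DeclareMathOperator{\PrePer}{PrePer}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Uniform boundedness for $P(z)+c$]{Uniform boundedness of rational preperiodic points for $z^d+c$ with $d\geq 4$, and for related families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field and let $d\geq 4$. We prove, unconditionally, that the number of $K$-rational preperiodic points of $z^d+c$ is bounded independently of $c\in K$. This is the case of the Morton--Silverman conjecture in which the family is unicritical of degree at least $4$ and the field is fixed. Looper obtained it from the $abc$ conjecture when $d\geq 5$, and from a generalization of that conjecture when $d=4$. We prove the same bound for the family $P(z)+c$, where $P\in K[z]$ is any polynomial of odd degree at least $5$. The proof combines a local analysis of the differences of periodic points with Faltings' theorems on curves and on subvarieties of abelian varieties.
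\end{abstract}

\maketitle

\section{Introduction}

For a rational function $f$ of degree $d\geq 2$ over a number field $K$, Northcott \cite{northcott} showed that only finitely many points of $K$ have finite forward orbit. Morton and Silverman \cite{ms94} conjectured that their number is bounded in terms of $d$ and $[K:\Q]$. For Latt\`es maps this follows from Merel's theorem \cite{merel}, and there are unconditional bounds for families of twists \cite{lmt} and for certain weighted homogeneous families \cite{ingram}. The standard test case, however, is the family $z^d+c$ over a fixed field $K$. When $d$ is odd and $K$ has a real place this case is elementary, since the map is increasing. In general, Benedetto's bound \cite{benedetto} grows with the number of primes in the denominator of $c$. Looper \cite{looper1} removed this dependence assuming the $abc$ conjecture for $d\geq 5$, and the $abcd$ conjecture for smaller $d$, and later treated all polynomials under the latter hypothesis \cite{looper2}; see \cite{dh, panraksa} for further conditional results. The analogue for $z^d+c$ over function fields is a theorem of Doyle and Poonen \cite{dp}. In this paper we give an unconditional proof over number fields for every $d\geq 4$, by a method which also applies to many families that are not unicritical.

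\begin{definition}
For $f\in K[z]$, let $\PrePer(f,K)$ be the set of $x\in K$ whose forward orbit under $f$ is finite. If $S$ is a finite set of primes of $K$, we call $P\in K[z]$ \textbf{$S$-monic} if its coefficients are $S$-integers and its leading coefficient is an $S$-unit.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $K$ be a number field, and let $P\in K[z]$ have degree $d\geq 4$. Suppose that $d$ is odd, or that $P\in K[z^k]$ for some $k\geq 3$. Then there is a constant $B(K,P)$ such that
\[\#\PrePer(P+c,K)\leq B(K,P)\qquad\text{for all }c\in K.\]
In particular, for every $d\geq 4$ the number of $K$-rational preperiodic points of $z^d+c$ is bounded in terms of $K$ and $d$.
\end{theorem}

\begin{remark}
The constant is ineffective, and it depends on $K$ rather than only on $[K:\Q]$. The degrees $d=2$ and $d=3$ are not covered.
\end{remark}

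The main step is to bound the periods. Here the bound is uniform in $P$ as well, and we obtain a partial result in the remaining even degrees.

\begin{theorem}\label{periods}
Let $K$ be a number field, $S$ a finite set of primes of $K$, and $d\geq 4$. There is a constant $N_0=N_0(K,S,d)$ with the following property. Let $P\in K[z]$ be $S$-monic of degree $d$, let $c\in K$ be arbitrary, and suppose that $P+c$ has a point of exact period $N$ in $K$.
\begin{enumerate}
\item[(a)] If $P\in K[z^k]$ for some $k\geq 3$, then $N\leq N_0$.
\item[(b)] If $d$ is odd, then $N\leq N_0$.
\item[(c)] In all cases, the largest odd divisor of $N$ is at most $N_0$.
\end{enumerate}
\end{theorem}

Over $\Q$ the argument sometimes gives the exact answer. We show in Example~\ref{overQ} that if $P\in\Z[z]$ is monic of degree $d\geq5$ with $d\equiv 1\pmod 4$, and the denominator of $c$ is prime to $d$, then every rational cycle of $P+c$ has length $1$ or $2$.

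The proof compares two local phenomena. At primes of good reduction, suitable ratios of differences of periodic points are units, as was observed by Narkiewicz \cite{narkiewicz} and by Morton and Silverman \cite{ms95}. At the primes in the denominator of $c$, the map expands small distances by a constant factor; this local picture also underlies \cite{benedetto, cg, looper1}. What matters for us is that the valuation of this factor is a multiple of $d-1$. The ratios are therefore $(d-1)$st powers up to a finite set of possibilities, and this set does not depend on $c$, however many primes divide its denominator. We can then use the descent of Darmon and Granville \cite{dg}, which was applied to valuations along a single wandering orbit in \cite{bridy}, to obtain points on one fixed curve over one fixed number field. Equations of Fermat--Catalan type were associated to periodic points of $z^d+c$ over $\Q$ by Panraksa \cite{panraksa}.

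Throughout, $f^n$ is the $n$th iterate of $f$, and discrete valuations are normalized to have value group $\Z$. We identify a prime with its valuation.

\section{Proof of Theorem~\ref{periods}}

We first establish the Diophantine statement that we need. It rests on two theorems of Faltings \cite{faltings83, faltings94}.

\begin{theorem}[Faltings]\label{faltings}
Let $L$ be a number field.
\begin{enumerate}
\item[(i)] A smooth, projective, geometrically irreducible curve over $L$ of genus at least $2$ has finitely many $L$-rational points.
\item[(ii)] If $\mathcal{A}$ is an abelian variety over $L$ and $\Sigma\subseteq\mathcal{A}(L)$, then the Zariski closure of $\Sigma$ in $\mathcal{A}_{\overline{L}}$ is a finite union of translates of abelian subvarieties.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{grid}
Let $K$ be a number field and $S$ a finite set of primes of $K$. Let $e,e'$ be integers such that either $e=e'\geq 3$, or $e\geq 4$ and $e'=2$. There is a constant $M=M(K,S,e,e')$ with the following property. If $A$ and $B$ are disjoint finite subsets of $K^\times$ such that
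\[v(a/b)\equiv 0 \pmod{e}\qquad\text{and}\qquad v(a/b-1)\equiv 0\pmod{e'}\]
for all $a\in A$, $b\in B$ and $v\notin S$, then $\min(\#A,\#B)\leq M$.
\end{proposition}

\begin{proof}
For each $n\geq1$, only finitely many classes in $K^\times/(K^\times)^n$ have valuation divisible by $n$ at every $v\notin S$. This follows from the finiteness of the class group and the finite generation of the $S$-units. Hence there is a finite extension $L/K$, depending only on $K,S,e,e'$, in which every $a/b$ is an $e$th power and every $a/b-1$ is an $e'$th power. Let $C$ be the smooth projective model of the smooth affine curve
\[s^{e'}=r^e-1,\]
and let $\varphi$ be the function $r^e$ on $C$. Then $a/b\in\varphi(C(L))$ for all $a\in A$ and $b\in B$. The genus of $C$ is $(e-1)(e-2)/2$ if $e'=e$, and $\lfloor (e-1)/2\rfloor$ if $e'=2$, so it is positive. If it is at least $2$, then we may take $M=\#C(L)$, by Theorem~\ref{faltings}(i).

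Suppose that $C$ has genus $1$, and make it an elliptic curve with origin $(r,s)=(1,0)$. Let $T\subseteq\Gm^4$ be the three-dimensional torus $t_1t_2=t_3t_4$, and set
\[\Sigma=\{(Q_1,\dots,Q_4)\in C(L)^4 : (\varphi(Q_1),\dots,\varphi(Q_4))\in T\}.\]
Let $V$ be an irreducible component of the Zariski closure of $\Sigma$. By Theorem~\ref{faltings}(ii), it is a translate of an abelian subvariety of $C^4$. Write $p_i:V\to C$ for the projections, and put $\varphi_i=\varphi\circ p_i$. Since $\Sigma\cap V$ is dense in $V$, the $\varphi_i$ are non-zero rational functions on $V$ satisfying
\begin{equation}\label{relation}
\varphi_1\varphi_2=\varphi_3\varphi_4.
\end{equation}
They define a rational map from $V$ to $T$ with finite fibers, so $\dim V\leq 3$.

We claim that $\dim V\leq 2$. Otherwise the map to $T$ is dominant. Any two coordinates on $T$ are algebraically independent, so $(p_1,p_j):V\to C^2$ is surjective for $j=2,3,4$. Up to translations this map is a homomorphism, and so all of its fibers have dimension $1$. Now $\varphi_1$ is non-constant, so it vanishes along some prime divisor $D\subset V$, and $p_1$ is constant on $D$. By \eqref{relation}, some $\varphi_j$ with $j\neq 1$ has a zero or a pole along $D$, so $p_j$ is constant on $D$ too. Thus the surface $D$ lies in a fiber of $(p_1,p_j)$, which is impossible. This proves the claim.

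It follows that the image of $\Sigma$ in $T$ is not Zariski dense. The homomorphism
\[\Gm^4\to T,\qquad (a,a',b,b')\mapsto (a/b,\ a'/b',\ a/b',\ a'/b)\]
is surjective, and it carries $A\times A\times B\times B$ into the image of $\Sigma$. Hence there is a non-zero polynomial $\Phi$ in four variables, independent of $A$ and $B$, which vanishes on $A\times A\times B\times B$. A non-zero polynomial cannot vanish on a product of sets each of which has more elements than its total degree. We may therefore take $M=\deg\Phi$.
\end{proof}

We turn to the local analysis. In the next two lemmas, $F$ is a field with a discrete valuation $v$, the polynomial $P\in F[z]$ has degree $d\geq 2$, integral coefficients and unit leading coefficient $a_d$, and $f=P+c$ with $c\in F$. All points are taken in $F$.

\begin{lemma}\label{good}
Suppose that $v(c)\geq 0$. Then every preperiodic point is integral, and the following hold.
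\begin{enumerate}
\item[(i)] If $x_0$ has exact period $N$ and $x_i=f^i(x_0)$ for $i\in\Z/N\Z$, then $v(x_i-x_j)$ depends only on $\gcd(i-j,N)$.
\item[(ii)] Suppose that $P\in F[z^k]$ and that $F$ contains a primitive $k$th root of unity. If $x\neq y$ are periodic, then $v(x-\eta y)=0$ for every $k$th root of unity $\eta\neq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v(x)<0$, then $v(f^n(x))=d^nv(x)$, so $x$ is not preperiodic. For integral $x$ and $y$ we have $v(f(x)-f(y))\geq v(x-y)$. If both points are periodic, then some iterate fixes both, and so
\begin{equation}\label{isometry}
v(f(x)-f(y))=v(x-y).
\end{equation}
Thus in (i) the quantity $w(h)=v(x_{i+h}-x_i)$ is independent of $i$. The ultrametric inequality gives $w(nh)\geq w(h)$ for all $n\geq 1$. Since $h$ and $\gcd(h,N)$ are multiples of each other in $\Z/N\Z$, part (i) follows.

In (ii), $f(x)-f(y)$ is an integral multiple of $x^k-y^k=(x-y)\prod_{\eta\neq 1}(x-\eta y)$. Each factor is integral, so \eqref{isometry} forces every $x-\eta y$ with $\eta\neq1$ to be a unit.
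\end{proof}

\begin{lemma}\label{bad}
Suppose that $v(c)<0$, that $v(d)=0$, and that $f$ has a preperiodic point. Put $m=-v(c)/d$.
\begin{enumerate}
\item[(i)] Every preperiodic point has valuation $-m$. In particular, $m$ is a positive integer.
\item[(ii)] If $x\neq y$ are preperiodic, then there is an integer $\ell(x,y)\geq 0$ such that
\[v(x-y)=-m+(d-1)\,m\,\ell(x,y).\]
\item[(iii)] Among any $d^2+1$ distinct preperiodic points there are three, say $x,y,z$, with $\ell(x,y)\geq \ell(x,z)+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v(x)<-m$, then $v(f(x))=dv(x)<v(x)$, and by induction the orbit of $x$ is infinite. If $v(x)>-m$, then $v(P(x))\geq\min(0,dv(x))>v(c)$, so $v(f(x))=-dm<-m$ and the orbit is again infinite. This proves (i).

Let $x\neq y$ be preperiodic. By (i) we have $v(x-y)\geq -m$. Suppose that the inequality is strict, so that $y/x$ has residue $1$. In
\[\frac{f(x)-f(y)}{x-y}=a_d\left(x^{d-1}+x^{d-2}y+\dots+y^{d-1}\right)+(\text{terms of lower degree}),\]
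the first expression on the right has valuation $-(d-1)m$, because $v(d)=0$. The other terms have valuation at least $-(d-2)m$. Therefore
\begin{equation}\label{expand}
v(f(x)-f(y))=v(x-y)-(d-1)m.
\end{equation}
The points $f(x)$ and $f(y)$ are again distinct and preperiodic. We may repeat this step as long as the valuation of the difference exceeds $-m$, and this valuation never falls below $-m$. So it equals $-m$ after finitely many steps, which proves (ii).

For (iii), we first show that a set of preperiodic points on which $\ell$ takes a single value $\ell_1$ has at most $d$ elements. By \eqref{expand} we may apply $f^{\ell_1}$ and assume that $\ell_1=0$. Fix a point $x_1$ of the set. The ratios $x/x_1$ then have distinct residues. On the other hand, $v(f(x))=-m>v(c)$ shows that $a_dx^d/c$ has residue $-1$ for every $x$ in the set. Hence the residues of the $x/x_1$ are $d$th roots of unity, and there are at most $d$ of them.

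Now take $d^2+1$ points, and let $\ell_0$ be the least value of $\ell$ on pairs of them. The relation ``$x=y$ or $\ell(x,y)>\ell_0$'' is an equivalence relation. It has at least two classes, and at most $d$ by what we just proved. Some class has more than $d$ elements, so $\ell$ is not identically $\ell_0+1$ on it. Choose $x,y$ in this class with $\ell(x,y)\geq\ell_0+2$, and choose $z$ in another class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{periods}]
Enlarge $S$ to contain the primes dividing $d$. Put $f=P+c$ and $e=d-1$, and let $x_i=f^i(x_0)$, for $i\in\Z/N\Z$, be a cycle of length $N$ in $K$. Call a prime $v\notin S$ \emph{good} if $v(c)\geq 0$, and \emph{bad} otherwise. By Lemma~\ref{bad}(ii), if $x\neq y$ and $x'\neq y'$ lie in $\PrePer(f,K)$, then
\begin{equation}\label{divisible}
v\left(\frac{x-y}{x'-y'}\right)\equiv 0\pmod e\qquad\text{for every bad }v.
\end{equation}
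In each case we construct sets $A$ and $B$ to which Proposition~\ref{grid} applies, and whose sizes tend to infinity with $N$.

\smallskip
(a) Since $k$ divides $d$, we may replace $K$ at the outset by its extension by the $d$th roots of unity, and so assume that $K$ contains a primitive $k$th root of unity $\zeta$. As $k\geq3$, the elements $1,\zeta,\zeta^2$ are distinct. Choose disjoint subsets $X,Y$ of $\{x_1,\dots,x_{N-1}\}$, each of size $\lfloor (N-1)/2\rfloor$, and set
\[A=\{x-\zeta x_0: x\in X\},\qquad B=\{\zeta^2y-\zeta x_0: y\in Y\}.\]
For $x\in X$ and $y\in Y$, the points $x$, $\zeta^2y$ and $\zeta x_0$ have the distinct periodic images $f(x)$, $f(y)$ and $f(x_0)$. They are therefore distinct and preperiodic, and in particular $A$ and $B$ are disjoint subsets of $K^\times$. For the corresponding $a\in A$ and $b\in B$ we have
\[\frac ab=\frac{x-\zeta x_0}{\zeta^2y-\zeta x_0},\qquad \frac ab-1=\frac{x-\zeta^2y}{\zeta^2y-\zeta x_0}.\]
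Both quantities are units at good primes, by Lemma~\ref{good}(ii). Both have valuation divisible by $e$ at bad primes, by \eqref{divisible}. Since $e\geq 3$, Proposition~\ref{grid} gives $\lfloor (N-1)/2\rfloor\leq M(K,S,e,e)$.

\smallskip
(b) Here $e$ is even and $e\geq 4$. We may assume that $N\nmid 6$. For each prime $q\geq 5$ dividing $N$, choose disjoint subsets $U_q,V_q$ of $(\Z/q\Z)\setminus\{0,6\}$, each of size $(q-3)/2$. Put $N'=\gcd(N,36)$ and
\begin{align*}
I&=\{i\in\Z/N\Z: i\equiv 1 \bmod{N'},\text{ and } (i\bmod q)\in U_q\text{ for all such }q\},\\
J&=\{j\in\Z/N\Z: j\equiv 7 \bmod{N'},\text{ and } (j\bmod q)\in V_q\text{ for all such }q\}.
\end{align*}
For all $i\in I$ and $j\in J$,
\begin{equation}\label{gcds}
i,\ j,\ i-6,\ j-6\ \text{ are prime to }N,\qquad\text{and}\qquad \gcd(i-j,N)=\gcd(6,N).
\end{equation}
In particular, $I$ and $J$ are disjoint and contain neither $0$ nor $6$. Their common size is
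\[\frac{N}{N'}\prod_{q\mid N,\ q\geq 5}\frac{q-3}{2q}.\]
This is a multiplicative function of $N$ with positive integer values. It tends to infinity along the prime powers, and hence it tends to infinity with $N$.

Since $x_0\neq x_6$, the numbers $\xi_i=(x_i-x_0)/(x_i-x_6)$, for $i\in I\cup J$, are distinct and non-zero. Let $A=\{\xi_i:i\in I\}$ and $B=\{\xi_j:j\in J\}$. Then
\[\frac{\xi_i}{\xi_j}=\frac{(x_i-x_0)(x_j-x_6)}{(x_i-x_6)(x_j-x_0)},\qquad
\frac{\xi_i}{\xi_j}-1=\frac{(x_i-x_j)(x_0-x_6)}{(x_i-x_6)(x_j-x_0)}.\]
At a bad prime, both valuations are divisible by the even integer $e$, by \eqref{divisible}. At a good prime, Lemma~\ref{good}(i) and \eqref{gcds} give
\[v(\xi_i/\xi_j)=0,\qquad v(\xi_i/\xi_j-1)=2\bigl(v(x_6-x_0)-v(x_1-x_0)\bigr).\]
Proposition~\ref{grid} now gives $\#I\leq M(K,S,e,2)$, which bounds $N$.

\smallskip
(c) Write $N=2^hn$ with $n$ odd, and assume that $n>1$. Put $x'_i=x_{2^hi}$ for $i\in\Z/n\Z$. Let $I$ be the set of $i\in\Z/n\Z$ whose residue modulo each prime $q\mid n$ lies in $\{1,\dots,(q-1)/2\}$, and let $J=-I$. Then $i$, $j$ and $i-j$ are prime to $n$ for all $i\in I$ and $j\in J$. As before, $\#I=n\prod_{q\mid n}(q-1)/(2q)$ tends to infinity with $n$.

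Take $A=\{x'_i-x'_0:i\in I\}$ and $B=\{x'_j-x'_0:j\in J\}$. The quantities
\[\frac ab=\frac{x'_i-x'_0}{x'_j-x'_0},\qquad \frac ab-1=\frac{x'_i-x'_j}{x'_j-x'_0}\]
are units at good primes by Lemma~\ref{good}(i), and have valuation divisible by $e$ at bad primes by \eqref{divisible}. Hence $\#I\leq M(K,S,e,e)$, which bounds $n$.
\end{proof}

\section{Examples}

When $K=\Q$ and no primes have to be excluded, classical results can replace Proposition~\ref{grid}, and the bound on periods becomes explicit.

\begin{example}\label{overQ}
Let $P\in\Z[z]$ be monic of degree $d\geq 5$ with $d\equiv 1\pmod 4$, and let $c\in\Q$ have denominator prime to $d$. We claim that every rational cycle of $P+c$ has length $N\leq 2$.

Every prime satisfies the hypotheses of Lemma~\ref{good} or of Lemma~\ref{bad}, so the valuation computations above hold with $S=\emptyset$. Suppose that $N\geq3$. If $N\nmid 6$ we use the construction in (b), and if $N\in\{3,6\}$ we use the one in (c). In either case $A$ and $B$ are non-empty. We obtain a rational number $t=a/b\neq 0,1$ such that, at every prime, the valuation of $t$ is divisible by $4$ and that of $t-1$ is even. Thus $t=\pm r^4$ and $t-1=\pm s^2$ with $r,s\in\Q^\times$, and so $s^2$ is one of $r^4-1$, $1-r^4$, $r^4+1$. This contradicts Fermat's theorem that the equations $X^4\pm Y^4=Z^2$ have no solutions in non-zero integers.

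The bound is attained, since $z^5-2z$ interchanges $1$ and $-1$.
\end{example}

\begin{example}
The preceding argument uses the congruence on $d$ only to ensure that the integer $(d-1)m$ in Lemma~\ref{bad} is divisible by $4$. This can be arranged through $c$ instead. Let $a$ and $b$ be coprime integers with $b$ odd, and let $f(z)=z^2+a/b^8$. At a prime $v$ dividing $b$ we have $m=4v(b)$, and so $f$ has no rational cycle of length greater than $2$. The same holds for $P(z)+a/b^6$ when $P\in\Z[z]$ is a monic cubic and $b$ is prime to $3a$. Some restriction on the denominator is needed in degree $2$, as $z^2-29/16$ has the cycle $-1/4\mapsto-7/4\mapsto 5/4\mapsto-1/4$.
\end{example}

\section{From periodic to preperiodic points}

To deduce Theorem~\ref{main}, we must bound the number of steps that a rational point can take before it enters a cycle. For $z^d+c$ one could use the gonality bounds of \cite{dp}. We give a direct argument for all $P$, which applies Lemma~\ref{bad} over a function field. As in Looper's work \cite{looper1, looper2}, the point is that the differences of preperiodic points would otherwise violate an inequality of $abc$ type, here the Riemann--Hurwitz formula.

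\begin{lemma}\label{tails}
Let $P\in K[z]$ have degree $d\geq 4$, let $n\geq 1$, and let $g\in K[c][z]$ be the $n$th iterate of $P(z)+c$. Put $R=\binom{d^2+1}{3}$ and $\lambda=R+d^2$. Then only finitely many pairs $(c,y)\in K^2$ satisfy
\begin{equation}\label{tailcurve}
g^{\lambda+1}(y)=g^{\lambda}(y)\neq g^{\lambda-1}(y).
\end{equation}
\end{lemma}

\begin{proof}
As a polynomial in $y$, the difference $g^{\lambda+1}(y)-g^\lambda(y)$ has leading coefficient in $K^\times$. So \eqref{tailcurve} defines a curve, and $c$ is non-constant on each of its geometric components. Let $C$ be the smooth projective model of one component. By Theorem~\ref{faltings}(i), applied over a field of definition of $C$, it is enough to prove that $C$ has genus at least $2$. Suppose instead that its genus is at most $1$.

In the field $F=\overline{K}(C)$, put $y_j=g^{\lambda-j}(y)$ for $0\leq j\leq\lambda$. Then $g(y_0)=y_0$, $g(y_j)=y_{j-1}$ for $j\geq1$, and $y_1\neq y_0$. It follows that the $y_j$ are distinct preperiodic points of $P+c$. We identify the points of $C$ with the corresponding valuations $v$ of $F$. Lemma~\ref{bad} applies at each pole of $c$, and Lemma~\ref{good} applies at all other points. At a pole of $c$ write $m_v=-v(c)/d$, and set $H=\sum m_v>0$.

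There are $R$ three-element subsets $\tau=\{i,j,l\}$ of $\{R,\dots,\lambda\}$. For each of them, fix an ordering and let
\[u_\tau=\frac{y_i-y_j}{y_i-y_l}\in F\setminus\{0,1\}.\]
Let $\mu_\tau(v)$ be the largest minus the smallest of $v(y_i-y_j)$, $v(y_i-y_l)$ and $v(y_j-y_l)$; the smallest value is attained at least twice. If $u_\tau$ is constant, then $\mu_\tau$ vanishes identically. Otherwise $\mu_\tau(v)$ is the ramification index of $u_\tau$ at $v$ when $v$ lies over $0$, $1$ or $\infty$, and it is zero elsewhere. In that case $\sum_v\mu_\tau(v)=3\deg u_\tau$, and the Riemann--Hurwitz formula gives
\[0\geq -2\deg u_\tau+\sum_{\mu_\tau(v)>0}(\mu_\tau(v)-1)=\frac13\sum_{\mu_\tau(v)>0}(\mu_\tau(v)-3).\]
Summing over $\tau$, we obtain
\begin{equation}\label{RH}
\sum_{\tau}\ \sum_{\mu_\tau(v)>0}(\mu_\tau(v)-3)\leq 0.
\end{equation}

Let $v$ be a pole of $c$. By Lemma~\ref{bad}(ii), each $\mu_\tau(v)$ is a multiple of $(d-1)m_v\geq 3$, so the terms of \eqref{RH} at $v$ are non-negative. By Lemma~\ref{bad}(iii), some $\tau$ has $\mu_\tau(v)\geq 2(d-1)m_v\geq 6m_v$, and its term is at least $3m_v$. The poles of $c$ therefore contribute at least $3H$ to \eqref{RH}.

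Now let $v(c)\geq 0$, so that all the $y_j$ are integral at $v$, and suppose that $\mu_\tau(v)>0$ for some $\tau$. Then $y_i$ and $y_j$ have the same residue for some $i>j\geq R$. The residue of $y_i$ is thus periodic under the reduction of $g$. Its orbit contains the residue of $y_0$, which is fixed, so these two residues are equal. Hence $v(y_l-y_0)>0$ for $1\leq l\leq i$.

Write $g(z)-y_0=(z-y_0)h(z)$, where $h$ has $v$-integral coefficients. Since $h(y_1)=0$, we have $v(h(y_l))>0$ for $1\leq l\leq i$. It follows that
\[v(y_{l-1}-y_0)\geq v(y_l-y_0)+1\qquad(2\leq l\leq i),\]
and so $v(y_1-y_0)\geq i>R$. By Lemmas~\ref{good} and~\ref{bad}(i), the non-zero function $y_1-y_0$ has at most $H$ poles, counted with multiplicity. There are consequently at most $H/R$ points $v$ of the kind just considered. Each occurs in at most $R$ terms of \eqref{RH}, and each term is at least $-2$.

The left side of \eqref{RH} is therefore at least $3H-2H>0$, a contradiction.
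\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $S$ so that $P$ is $S$-monic. By Theorem~\ref{periods}(a) or (b), there is an integer $n$, independent of $c$, which is divisible by the length of every $K$-rational cycle of $P+c$. Let $g$ and $\lambda$ be as in Lemma~\ref{tails}, and let $E\subset K$ be the finite set of parameters $c$ for which \eqref{tailcurve} has a solution $y\in K$.

Suppose that $c\notin E$ and $x\in\PrePer(P+c,K)$. Some $g^j(x)$ is fixed by $g$; take $j$ minimal. If $j\geq\lambda$, then $y=g^{j-\lambda}(x)$ satisfies \eqref{tailcurve}. So $j<\lambda$, and $x$ is a root of $g^{\lambda}(z)-g^{\lambda-1}(z)$. This gives $\#\PrePer(P+c,K)\leq d^{n\lambda}$. For each of the finitely many $c\in E$, the set $\PrePer(P+c,K)$ is finite by Northcott's theorem \cite{northcott}, and the result follows.
\end{proof}

We close by indicating where the method stops. For $d=3$ the curve in the proof of Proposition~\ref{grid} would be a conic, and for $d=2$ the congruence \eqref{divisible} is empty.

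For a general $P$ of even degree $d\geq4$, Theorem~\ref{periods}(c) and Lemma~\ref{tails} reduce uniform boundedness to a bound on the power of $2$ dividing a period. Among any three indices, two have the same parity, so the construction in (c) does not reach this factor. The construction in (b) does reach it, but there the valuation of $a/b-1$ is even at the good primes and divisible by $d-1$ at the bad ones. When $d-1$ is odd, these conditions have no common modulus.

Finally, the field $L$ in Proposition~\ref{grid} depends on the class group and the units of $K$. A bound in terms of $[K:\Q]$ alone, as predicted by Morton and Silverman, would require a further idea.

\end{document}
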